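\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=3cm]{geometry}
\newtheorem{thmx}{Theorem}\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem*{assumptions}{The Assumptions}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\B}{\mathbb B}
\newcommand{\Pk}{\mathbb P^k}\newcommand{\PP}{\mathbf P}\newcommand{\EE}{\mathbf E}
\newcommand{\LL}{\mathcal L}\newcommand{\QQ}{\mathcal Q}\newcommand{\FF}{\mathcal F}
\DeclareMathOperator{\Li}{Li}\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}\DeclareMathOperator{\tr}{tr}

\begin{document}
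\title[Prime orbit theorems without conformality]{Prime orbit theorems without conformality: analytic repellers and endomorphisms of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove prime orbit theorems with power-saving error terms for dynamical systems that are not conformal. For a mixing real-analytic repeller of any dimension and an eventually positive real-analytic potential, a power saving holds if and only if the potential is not cohomologous to a locally constant function. We obtain a corresponding criterion for every holomorphic endomorphism of $\Pk$, with no hypothesis on its critical orbits. It applies to real-analytic potentials and to the logarithm of the Jacobian, once a large constant is added. The main step is a Dolgopyat estimate that assumes no conformality, pinching, or doubling. We derive it from Siu's theorem on Lelong numbers.
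\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The periodic orbits of an expanding map behave in many ways like prime numbers. When they are ordered by a suitable length, their number is asymptotic to a logarithmic integral \cite{PP90}, and a power saving in the error term reflects a zero-free strip for a zeta function. Sullivan's dictionary suggests such results in complex dynamics, by analogy with the prime geodesic theorem. F.~Naud \cite{Na05} proved a power saving for analytic Cantor repellers in the line, and H.~Oh and D.~Winter \cite{OW17} proved one for hyperbolic rational maps. Z.~Li and T.~Zheng \cite{LZ} then allowed critical points in the Julia set. They treated expanding Thurston maps with H\"older potentials that satisfy a strong non-integrability condition. For Latt\`es maps with smooth potentials they found a necessary and sufficient condition.

These theorems rest on the cancellation argument of D.~Dolgopyat \cite{Do98}. In each of them the dynamics is conformal for some metric, so the small pieces of a Markov partition are roughly round. This is what gives a lower bound for the oscillation of the temporal distance at every scale. The same is true of the work on fractal sets in \cite{LP23, ARW}.

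In higher dimensions the pieces become thin and bent, and a fractal set may be far from uniformly spread inside them. The non-conformal results known to us use full-dimensional invariant sets \cite{AGY06}, extra hypotheses on distortion \cite{St11}, or a Lie group structure \cite{CS}. For endomorphisms of $\Pk$, periodic points are known to equidistribute \cite{BD99}, even exponentially fast \cite{DDK}, and there is a spectral theory of Ruelle operators \cite{BiD24}. We know of no prime orbit theorem with an error term for them when $k\ge2$.

In this paper we remove conformality, in the real-analytic category. For a map $f$, a potential $\phi$, and a primitive periodic orbit $\gamma$, put
\[
l_{f,\phi}(\gamma)\coloneqq\sum_{x\in\gamma}\phi(x),\qquad
\pi_{f,\phi}(T)\coloneqq\operatorname{card}\{\gamma: l_{f,\phi}(\gamma)\le T\}.
\]
Let $s_0$ be the abscissa of convergence of $\sum_\gamma e^{-s\,l_{f,\phi}(\gamma)}$, and let $\Li(y)\coloneqq\int_2^y du/\log u$. We ask when there is $\delta>0$ such that
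\begin{equation}\label{POT}
\pi_{f,\phi}(T)=\Li\bigl(e^{s_0T}\bigr)+O\bigl(e^{(s_0-\delta)T}\bigr)\qquad\text{as }T\to+\infty.
\end{equation}

An \emph{analytic repeller} is an infinite compact set $X$ in a real-analytic manifold, together with a real-analytic map $f$ defined near $X$. We require that $f(X)=X$, that $Df$ is uniformly expanding along $X$, and that every forward orbit which stays near $X$ lies in $X$.

\begin{thmx}[Prime Orbit Theorem for analytic repellers]\label{A}
Let $f\colon X\to X$ be a topologically mixing analytic repeller. Let $\phi$ be real-analytic near $X$ and eventually positive on $X$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\phi$ is not cohomologous in $C(X)$ to a locally constant function.
\item[(ii)] The estimate \eqref{POT} holds for some $\delta>0$.
\end{enumerate}
\end{thmx}

If $X$ is connected, then (i) says that $\phi$ is not cohomologous to a constant, which is the criterion found in \cite{LZ} for Latt\`es maps. Theorem~\ref{A} applies to $\phi=\log|\Jac f|$ for every endomorphism of $\Pk$ that is expanding on the support of its measure of maximal entropy. This is the problem of Oh and Winter in dimension $k$.

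We next drop uniform expansion as well. Let $f$ be any holomorphic endomorphism of $\Pk$ of degree $d\ge2$. Let $\mu$ be its measure of maximal entropy and $J\coloneqq\operatorname{supp}\mu$. Take a $\mu$-typical point $x$, and choose a backward orbit by picking each preimage with equal probability. Almost surely the corresponding inverse branches $g_j$ of $f^j$ are defined near $x$, and for the potentials below the series
\[
\Delta(y)\coloneqq\sum_{j\ge1}\bigl(\phi(g_j(y))-\phi(g_j(x))\bigr)
\]
converges near $x$. By analogy with \cite{LZ}, call $\phi$ \emph{locally integrable} if two independent choices almost surely give the same function on a neighborhood of $x$ in $J$.

\begin{thmx}[Prime Orbit Theorem for endomorphisms of $\Pk$]\label{B}
For every holomorphic endomorphism $f$ of $\Pk$, $k\ge1$, of degree at least $2$, there is $\kappa_f>0$ with the following property. Let $\psi\colon\Pk\to\R$ be real-analytic, let $\alpha\in\R$, and let
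\[
\phi\coloneqq\kappa+\psi+\alpha\log|\Jac f|,\qquad\text{where }\kappa>\kappa_f\,(\|\psi\|_\infty+|\alpha|).
\]
Count repelling periodic orbits, or all periodic orbits if $\alpha=0$. Then $0<s_0<\infty$, and the following are equivalent:
\begin{enumerate}
\item[(i)] $\phi$ is not locally integrable.
\item[(ii)] The estimate \eqref{POT} holds for some $\delta>0$.
\end{enumerate}
\end{thmx}

The critical set may meet $J$ and be recurrent, and there may be an exceptional set. Condition (i) holds for generic $\psi$ (Remark~\ref{generic}). The theorem has two limitations. We do not know whether $\kappa_f$ can be dispensed with, and our method needs analyticity. In particular it does not contain the results of \cite{LZ} on H\"older potentials.

Both theorems follow from one statement about countable systems of holomorphic contractions, which we call \emph{loop systems} (Definitions~\ref{loop} and~\ref{LI}).

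\begin{thmx}[Zeta functions of loop systems]\label{C}
If a loop system is not locally integrable, then for some $\epsilon>0$ its zeta function extends to a non-vanishing holomorphic function on $\{\Re s>s_0-\epsilon\}$, except for a simple pole at $s_0$. Moreover, its prime cyclic words satisfy \eqref{POT}. If the system is locally integrable, then \eqref{POT} fails for every $\delta>0$.
\end{thmx}

The new ingredient is a substitute for the Koebe distortion theorem. For a composition $g_w$ of the contractions, the function $\log\|Dg_w\|$ is plurisubharmonic, and its oscillation need not be bounded. We show that a large oscillation is halved, on average, by appending a few random letters to $w$. Otherwise a limit of these functions would have positive Lelong numbers on a set of positive measure, and Siu's theorem rules this out. So the distortion returns to a bounded range often enough for cancellation to occur.

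Drift inequalities of this kind go back to G.~Margulis \cite{EM04}. Large deviations replace the doubling property also in \cite{TZ23, LP23}. The passage from operator bounds to counting follows D.~Ruelle \cite{Ru90} and M.~Pollicott and R.~Sharp \cite{PS98}. For Theorem~\ref{B} we combine the inverse branches of J.-Y.~Briend and J.~Duval \cite{BD99, BD01} with the nice sets of J.~Rivera-Letelier \cite{RL07} (see also \cite{Db11}). A related inducing scheme on $\Pk$ appears in \cite{SUZ14}.

The paper is organized as follows. Sections~\ref{sN} and~\ref{sP} contain notation and background. Section~\ref{sA} reduces a loop system to a normal form, recorded as \emph{the Assumptions}. Section~\ref{sZ} deduces Theorem~\ref{C} from an $L^2$ estimate, which is proved in Section~\ref{sD}. Theorems~\ref{A} and~\ref{B} are proved in Sections~\ref{sR} and~\ref{sE}.

\section{Notation}\label{sN}

We write $\B_r$ for the open ball of radius $r$ about $0$ in $\C^m$. The letters $C$ and $c$ denote positive constants, and $\rho$ a constant in $(0,1)$. They may change from line to line.

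The length of a word $w$ is $|w|$. For an infinite word $\omega=\omega_1\omega_2\cdots$, we put $\omega|_j\coloneqq\omega_1\cdots\omega_j$. The shift is $\sigma$, and $\FF_j$ is the $\sigma$-algebra generated by $\omega|_j$. A \emph{prime cyclic word} is a word that is not a proper power, taken up to cyclic permutation.

A word is \emph{unbordered} if no proper non-empty prefix of it is a suffix. Two occurrences of such a word cannot overlap. Every word $v$ extends to an unbordered one: if $v$ begins with the letter $a$ and $a'\neq a$, take $va(a')^n$ with $n>|v|$.

\section{Preliminaries}\label{sP}

\subsection{Loop systems}

\begin{definition}\label{loop}
A \emph{loop system} consists of a countable alphabet with at least two letters, a compact set $K\subset\C^N$, an open set $\Omega\supset K$, and holomorphic maps $g_w\colon\Omega\to\C^N$ and $\tau_w\colon\Omega\to\C$ for all words $w$. We require that $g_w(K)\subset K$, $\tau_w(K)\subset\R$, and that
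\[
g_{uv}=g_u\circ g_v,\qquad \tau_{uv}=\tau_u\circ g_v+\tau_v
\]
near $K$, with $g_\emptyset=\mathrm{id}$ and $\tau_\emptyset=0$. For some $\theta\in(0,1)$, the following must hold.
\begin{enumerate}
\item[(L1)] $\|Dg_w\|\le C\theta^{|w|}$ and $\diam g_w(K)\le C\theta^{|w|}$. The points $x(\omega)$ defined by $\{x(\omega)\}=\bigcap_jg_{\omega|_j}(K)$ are dense in $K$.
\item[(L2)] Let $x_w\in K$ be the fixed point of $g_w$, and $\ell(w)\coloneqq\tau_w(x_w)$. Then $\ell(w)\ge c|w|$, $\|d\tau_w\|\le C$, and $|\tau_w-\ell(w)|\le C$ on $K$.
\item[(L3)] $Dg_w$ is invertible and $\|(Dg_w)^{-1}\|\le e^{C\ell(w)}$.
\item[(L4)] Let $s_0$ be the abscissa of convergence of $\sum_we^{-s\ell(w)}$. There is $s_1<s_0$ such that the sum $\sum_ae^{-s_1\ell(a)}$ over letters converges.
\end{enumerate}
\end{definition}

The sets $g_w(K)$ are called \emph{cylinders}. They may overlap. Every non-empty relatively open subset of $K$ contains one. The \emph{zeta function} is
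\[
\zeta(s)\coloneqq\prod_{w\text{ prime cyclic}}\bigl(1-e^{-s\ell(w)}\bigr)^{-1}=\exp\sum_{n\ge1}\frac{Z_n(s)}n,\qquad Z_n(s)\coloneqq\sum_{|w|=n}e^{-s\ell(w)}.
\]
By (L2), $\ell(uv)=\ell(u)+\ell(v)+O(1)$. Hence $Z_n(s)\asymp e^{nP(s)}$ for real $s\ge s_1$, where $P$ is convex and strictly decreasing. Moreover $0<s_0<\infty$ and $P(s_0)=0$.

By \cite[Chapter~2]{MU03} there is a shift-invariant Gibbs measure $\PP$ on infinite words with $\PP(\omega|_{|w|}=w)\asymp e^{-s_0\ell(w)}$. We write $\EE$ for its expectation. The Gibbs property gives:
\begin{equation}\label{gibbs}
\text{given $\FF_j$, the law of $\sigma^j\omega$ has density in $[C_0^{-1},C_0]$ with respect to $\PP$.}
\end{equation}

\begin{lemma}\label{avoid}
For each word $v$ there is $s<s_0$ such that $\sum e^{-s\ell(u)}<\infty$, where $u$ runs over the words that do not contain $v$.
\end{lemma}

\begin{proof}
The sum over $|u|=n$ is $O(\rho^n)$ at $s=s_0$ by \eqref{gibbs}, and it is at most $C^n$ at $s=s_1$. Apply H\"older's inequality.
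\end{proof}

Fix $x_*\in K$. For a left-infinite word $\xi$, let $\xi^n$ be its suffix of length $n$. By (L1) and (L2), after shrinking $\Omega$, the limit
\[
\Delta_\xi\coloneqq\lim_{n\to\infty}\bigl(\tau_{\xi^n}-\tau_{\xi^n}(x_*)\bigr)
\]
exists uniformly on $\Omega$ and uniformly in $\xi$. It satisfies $\Delta_{\xi v}=\Delta_\xi\circ g_v+\tau_v+\mathrm{const}$.

\begin{definition}\label{LI}
The functions $\Delta_\xi-\Delta_{\xi'}+\mathrm{const}$ are the \emph{temporal distances}. A loop system is \emph{locally integrable} if all of them are locally constant on $K$.
\end{definition}

If $F$ is a temporal distance, then so is $F\circ g_v$.

\subsection{Plurisubharmonic functions}

Let $U\not\equiv-\infty$ be plurisubharmonic (psh) and bounded above on $\B_2$. Put $\beta(U)\coloneqq\sup_{\B_2}U-\sup_{\B_1}U$. For $|x|\le1/10$ we have $\B_1\subset B(x,1.1)$ and $B(x,1.9)\subset\B_2$. Since $\sup_{B(x,r)}U$ is convex in $\log r$, it follows that
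\begin{equation}\label{three}
\sup_{B(x,r)}U\ge\sup_{\B_2}U-C\beta(U)\bigl(1+\log(1/r)\bigr),\qquad 0<r\le1.
\end{equation}
We use two further facts; see \cite{De}.

First, a sequence of psh functions $U_n\le0$ on $\B_2$ with $\sup_{\B_1}U_n=-1$ has a subsequence converging almost everywhere to a psh function $U\not\equiv-\infty$. Along it, $\liminf\sup_BU_n\ge\sup_BU$ for every open ball $B\subset\B_2$.

Second, the \emph{Lelong number} of $U$ at $x$ is $\lim_{r\to0}(\sup_{B(x,r)}U)/\log r$. By Siu's theorem \cite{Si74}, it vanishes outside a countable union of proper analytic subsets of $\B_2$. Each of these lies in the zero set of a non-zero holomorphic function on $\B_2$.

\section{The Assumptions}\label{sA}

\begin{assumptions}
We are given a loop system in $\C^m$, $m\ge1$, with $\Omega=\B_3$, such that:
\begin{enumerate}
\item[(A1)] $g_a(\B_3)\subset\B_{1/10}$ for every letter $a$. Hence $\|Dg_a\|\le1/10$ on $\B_2$.
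\item[(A2)] No non-zero holomorphic function on $\B_2$ vanishes on a cylinder.
\item[(A3)] There is a letter $o$ with $\tau_o$ constant. There are $c_1>0$ and a finite set $\mathcal W$ of words such that $\max_{w\in\mathcal W}|\tau_w(x)-\tau_w(y)|\ge c_1|x-y|$ for all $x,y\in K$.
\end{enumerate}
\end{assumptions}

We show that every system which is not locally integrable can be brought to this form.

\begin{lemma}\label{closure}
For every loop system, $K$ lies in a locally closed complex submanifold $Z\subset\Omega$ with finitely many components and the following property. If a holomorphic function on a connected open set $Z'\subset Z$ vanishes on a cylinder contained in $Z'$, then it vanishes identically.
\end{lemma}

\begin{proof}
Take $Z\supset K$ of pure dimension, as small as possible, and discard the components that miss $K$. Suppose that $G\not\equiv0$ vanishes on a cylinder. We may assume that the cylinder lies in a chart.

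Consider a partial derivative of $G$ of least order that does not vanish on the whole cylinder. It is a first derivative of a function $G_1$ that does. Near some point of the cylinder, $\{G_1=0\}$ is therefore a smooth hypersurface $Y$ of $Z$, and it contains a smaller cylinder $g_w(K)$. By (L3), $g_w^{-1}(Y)$ is a submanifold that contains $K$ and has smaller dimension than $Z$. This is a contradiction.
\end{proof}

In particular, a system is locally integrable exactly when all temporal distances are constant on each component of $Z$.

\begin{prop}\label{reduce}
Every loop system has a word $v$ with the following property. Take as new letters the words $vu$, where $u$ does not contain $v$. If the system is locally integrable, then $\ell$ is additive on words in the new letters. If it is not, then the new letters index a system that satisfies the Assumptions and has the same $\ell$ and $s_0$.
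\end{prop}

\begin{proof}
Choose a component of $Z$, one that carries a non-constant temporal distance if possible. Let $m$ be maximal such that $dF_1\wedge\dots\wedge dF_m\not\equiv0$ on it for some temporal distances $F_i$. Thus $m=0$ exactly in the locally integrable case. By Lemma~\ref{closure}, this form is non-zero at some $p\in K$.

Take a small neighborhood $O$ of $p$ in $Z$, with coordinates $(z,z')\in\B_3\times\B_3'$ centered at $p$, in which $z_i$ is a constant multiple of $F_i-F_i(p)$. We arrange that the coordinates extend to a neighborhood of $\overline O$. By the maximality of $m$, every temporal distance depends only on $z$ in $O$.

Let $v$ be a long unbordered word with $g_v(K)$ very close to $p$. The words in the new letters are exactly the words that begin with $v$. For such a word $w$, the map $g_w$ sends $O$ into a tiny neighborhood of $p$, and it sends $K\cap O$ into $Z$. Apply Lemma~\ref{closure} to the local equations of $Z$ composed with $g_w$. This gives $g_w(O)\subset O$. Since $F_i\circ g_w$ is a temporal distance, $z\circ g_w$ depends only on $z$. So $g_w$ descends to a map $\bar g_w\colon\B_3\to\B_{1/10}$. It satisfies (L3) because $D(g_w|_O)$ is block triangular.

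Let $\eta\coloneqq\cdots vvv$, and put
\[
\bar\tau_w\coloneqq\tau_w+\Delta_\eta\circ g_w-\Delta_\eta=\Delta_{\eta w}-\Delta_\eta+\mathrm{const}.
\]
This function depends only on $z$, and it takes the value $\ell(w)$ at $x_w$. If $m=0$, every $\bar\tau_w$ is constant, so $\ell$ is additive.

Now let $m\ge1$, and let $\bar K$ be the projection of $g_v(K)$. Then (L1), (L2), and (A1) hold. Since $\ell(vw)=\ell(w)+O(1)$, the abscissa $s_0$ is unchanged, and Lemma~\ref{avoid} gives (L4). Lemma~\ref{closure} gives (A2).

Finally, $\bar\tau_v$ is constant, so we take $o\coloneqq v$. Up to constants, $\bar\tau_{v\xi^n}\to\Delta_\xi-\Delta_\eta$ uniformly on $\B_3$. Hence the identity map of $\B_1$ is a $C^1$ limit of maps whose coordinates are fixed multiples of differences $\bar\tau_w-\bar\tau_{w'}$, up to constants. This gives (A3).
\end{proof}

The prime cyclic words in the new letters are the original ones that contain $v$. By Lemma~\ref{avoid}, the others contribute $O(e^{(s_0-\delta)T})$ to the counting function. They contribute to $\zeta$ an Euler factor that converges absolutely on $\{\Re s>s_0-\delta\}$, for some $\delta>0$.

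\section{From the Ruelle operator to the zeta function}\label{sZ}

\subsection{Operator norm}

We work under the Assumptions. For $\Re s>s_1$, the \emph{Ruelle operator}
\[
\LL_su\coloneqq\sum_ae^{-s\tau_a}\,u\circ g_a
\]
acts on Lipschitz functions on $K$ and is holomorphic in $s$. We regard functions on $K$ as functions of $\omega$ through $x(\omega)$.

By the Ruelle--Perron--Frobenius theorem \cite[Chapter~2]{MU03}, the eigenvalue $1$ of $\LL_{s_0}$ is simple, with a Lipschitz eigenfunction $h>0$, and the rest of the spectrum lies in a smaller disk. Put $p_w\coloneqq e^{-s_0\tau_w}\,h\circ g_w/h$ and $\QQ_bu\coloneqq h^{-1}\LL_{s_0+ib}(hu)$. Then $\sum_{|w|=n}p_w=1$ and
\[
\QQ_b^nu=\sum_{|w|=n}p_we^{-ib\tau_w}u\circ g_w,\qquad \|\QQ_0^nu-\EE u\|_\infty\le C\rho^n\Lip(u).
\]
Also $\EE[u_1\,\QQ_0u_2]=\EE[(u_1\circ\sigma)\,u_2]$.

For $|b|\ge1$ let $\|u\|_b\coloneqq\|u\|_\infty+\Lip(u)/|b|$. By (L2) there is $C_1\ge1$ such that, for all $w$ and all $x,y\in K$,
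\begin{equation}\label{weights}
p_w(y)\le C_1p_w(x),\qquad
\bigl|(p_we^{-ib\tau_w})(x)-(p_we^{-ib\tau_w})(y)\bigr|\le C_1|b||x-y|\,p_w(x).
\end{equation}
Hence
\begin{equation}\label{LY}
\|\QQ_b^nu\|_b\le C\|u\|_\infty+10^{-n}\|u\|_b.
\end{equation}
The following estimate is the core of the paper. It is proved in Section~\ref{sD}.

\begin{theorem}\label{L2}
Under the Assumptions, $\EE|\QQ_b^nu|^2\le C|b|^{-c}$ whenever $|b|\ge2$, $\|u\|_b\le1$, and $n\ge C\log|b|$.
\end{theorem}

\begin{prop}\label{norm}
There are $\epsilon,b_0>0$ such that $\|\LL_s^n\|_b\le C|b|^C\rho^n$ for all $n$, whenever $|\Re s-s_0|\le\epsilon$ and $b=\Im s$ satisfies $|b|\ge b_0$.
\end{prop}

\begin{proof}
Let $n_1\coloneqq\lceil A\log|b|\rceil$ with $A$ large. Let $\|u\|_b\le1$ and $u_1\coloneqq\QQ_b^{n_1}u$. By Theorem~\ref{L2} and \eqref{LY},
\[
\|\QQ_b^{n_1}u_1\|_\infty\le\bigl\|\QQ_0^{n_1}|u_1|\bigr\|_\infty\le\EE|u_1|+C\rho^{n_1}|b|\le C|b|^{-c}.
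\]
Another use of \eqref{LY} gives $\|\QQ_b^{3n_1}\|_b\le C|b|^{-c}$. The same bound holds, with the same $n_1$, for all frequencies in $[b-1,b+1]$.

Consider a disk of small fixed radius about $s_0+ib$. On it we have the trivial bound $\|\LL_s^n\|_b\le Ce^{nP(\Re s)}$. So the subharmonic function $\log\|\LL_s^{3n_1}\|_b$ is at most $C\log|b|$ on the disk, and at most $C-c\log|b|$ on its vertical diameter. By the two-constants theorem, $\|\LL_s^{3n_1}\|_b\le|b|^{-c/2}$ on a smaller disk of fixed radius, if $|b|$ is large. Divide $n$ by $3n_1$ and use the trivial bound for the remainder.
\end{proof}

\subsection{Proof of Theorem~\ref{C}}

Apply Proposition~\ref{reduce}. It suffices to treat the words in the new letters.

\emph{The locally integrable case.} Here $1/\zeta(s)=1-\sum_ae^{-s\ell(a)}$, which vanishes at $s_0$. By Dirichlet's approximation theorem there are $b_n\to\infty$ with $e^{-ib_n\ell(a)}\to1$ for every $a$. By Hurwitz's theorem, $1/\zeta$ has zeros at points $s_0+ib_n+o(1)$. But \eqref{POT} would imply that $s_0$ is the only pole of $\zeta'/\zeta$ in some half-plane $\{\Re s>s_0-\delta'\}$. So \eqref{POT} fails.

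From now on the Assumptions hold. Take $\epsilon$ so small that $e^{P(s_0-\epsilon)}<2$.

\emph{High frequencies.} Put $x_\emptyset\coloneqq x_*$ and $Y_j\coloneqq\sum_{|w|=j}\LL_s^{n-j}(e^{-s\tau_w})(x_w)$ for $0\le j\le n$. Then $Y_n=Z_n(s)$ and $Y_0=\LL_s^n1(x_*)$. Let $w^-$ be $w$ without its last letter. Then
\[
Y_j-Y_{j-1}=\sum_{|w|=j}\Bigl(\LL_s^{n-j}(e^{-s\tau_w})(x_w)-\LL_s^{n-j}(e^{-s\tau_w})(x_{w^-})\Bigr).
\]
We have $|x_w-x_{w^-}|\le C10^{-j}$ and $\sum_{|w|=j}\|e^{-s\tau_w}\|_b\le C2^j$. So Proposition~\ref{norm} gives $|Z_n(s)|\le C|b|^C\rho^n$. Thus $\log\zeta$ is holomorphic and $O(|b|^C)$ for $|\Re s-s_0|<\epsilon$ and $|b|>b_0$. By Cauchy's estimate, so is $\zeta'/\zeta$ in a slightly smaller region.

\emph{Low frequencies.} For $\Re s>s_1$, the operator $\LL_s$ is of trace class on the Bergman space of $\B_2$, and
\[
\tr\LL_s^n=\sum_{|w|=n}\frac{e^{-s\ell(w)}}{\det(1-Dg_w(x_w))};
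\]
see \cite{Ru76, BJ08}. Hence $Z_n(s)-\tr\LL_s^n=O(5^{-n})$ for $\Re s>s_0-\epsilon$. So $\zeta(s)\det(1-\LL_s)$ is holomorphic and non-vanishing there.

By (A2), restriction to $K$ embeds the Bergman space in the Lipschitz space. Suppose that the determinant vanishes at $s_0+ib$. Then $\QQ_bu=u$ for some Lipschitz $u\ne0$. From $|u|\le\QQ_0|u|$ we see that $|u|$ is constant, and then that $e^{-ib\tau_a}u\circ g_a=u$ for all $a$. So $\QQ_{qb}u^q=u^q$ for every integer $q\ge1$, and Proposition~\ref{norm} forces $b=0$.

The determinant does vanish at $s_0$, since $\zeta(s)\to\infty$ as $s\downarrow s_0$. The zero is simple, because the leading eigenvalue $e^{P(s)}$ is simple and $P'(s_0)<0$. After decreasing $\epsilon$, the statement about $\zeta$ follows.

So $\zeta'/\zeta$ has polynomial growth in a half-plane $\{\Re s>s_0-\epsilon\}$, away from its only pole $s_0$. The standard contour argument \cite[Section~3]{PS98} now gives \eqref{POT}. \qed

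\section{The cancellation estimate}\label{sD}

In this section we prove Theorem~\ref{L2}. By symmetry we take $b\ge2$.

\subsection{Damping functions}

\begin{lemma}\label{damp}
There are $R\in\mathbb N$ and $c_0>0$ with the following property. If $\|u\|_b\le1$, then there are functions $\chi_i\colon K\to[1/2,1]$, $i\ge1$, such that
\begin{equation}\label{prod}
\EE|\QQ_b^{Rn}u|^2\le\EE\prod_{i=1}^n\chi_i\bigl(x(\sigma^{Ri}\omega)\bigr)\qquad\text{for all }n,
\end{equation}
and such that each $\chi=\chi_i$ satisfies
\begin{equation}\label{pair}
\min\{\chi(x),\chi(y)\}\le1-c_0(b|x-y|)^2\qquad\text{whenever }b|x-y|\le c_0.
\end{equation}
\end{lemma}

\begin{proof}
Let $A\coloneqq3C_1$. Choose $R$ larger than the lengths of the words in $\mathcal W$, with $A10^{-R}\le\min\{1,c_1/32\}$. Call a pair $(u,W)$ of continuous functions \emph{admissible} if $W>0$, $|u|^2\le W$, and
\[
|u(x)-u(y)|\le Ab|x-y|\,(W(x)+W(y))^{1/2}.
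\]
The pair $(u,1)$ is admissible. Given an admissible pair, put
\[
u'\coloneqq\QQ_b^Ru,\qquad M\coloneqq\QQ_0^RW,\qquad W'\coloneqq\tfrac12(M+|u'|^2),\qquad \chi\coloneqq W'/M.
\]
Then $|u'|^2\le W'\le M\le2W'$. By \eqref{weights} and the Cauchy--Schwarz inequality,
\[
|u'(x)-u'(y)|\le C_1(1+A10^{-R})\,b|x-y|\,(M(x)+M(y))^{1/2}.
\]
As $2\sqrt2\,C_1\le A$, the pair $(u',W')$ is admissible. Iterating gives majorants $W_n=\chi_n\QQ_0^RW_{n-1}$ with $W_0=1$, and \eqref{prod} follows by duality.

To prove \eqref{pair}, let $\delta\coloneqq b|x-y|\in(0,c_0]$. Suppose that $\chi>1-c_0\delta^2$ at both points, and that $M(y)\le M(x)$. Take the word given by (A3) for $x$ and $y$, and pad it on the left with the letter $o$ to a word $w$ of length $R$. This changes $\tau_w$ only by a constant. Let $w'\coloneqq o^R$. The weights $p_w$ and $p_{w'}$ are at least some $p_*>0$ independent of $x$ and $y$.

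Write $X_v\coloneqq e^{-ib\tau_v}u\circ g_v$. At both $x$ and $y$ we have
\[
\sum_{|v|=R}p_v\Bigl(|X_v-u'|^2+\bigl(W\circ g_v-|X_v|^2\bigr)\Bigr)=M-|u'|^2<2c_0\delta^2M,
\]
and all the terms are non-negative. Put $e\coloneqq(2c_0/p_*)^{1/2}\delta$, which is at most $1/4$ if $c_0$ is small. For $v\in\{w,w'\}$ we get, at both points,
\[
|X_v-u'|\le eM^{1/2},\qquad W\circ g_v\le2M,\qquad |u'|\ge\tfrac12M^{1/2}.
\]
Admissibility gives $|u(g_vx)-u(g_vy)|\le2A10^{-R}\delta M(x)^{1/2}$. Hence
\[
\bigl|e^{ib\tau_v(x)}u'(x)-e^{ib\tau_v(y)}u'(y)\bigr|\le2(e+A10^{-R}\delta)M(x)^{1/2},\qquad v\in\{w,w'\}.
\]
Since $\tau_{w'}$ is constant, these two inequalities yield
\[
\tfrac12\bigl|e^{ib(\tau_w(x)-\tau_w(y))}-1\bigr|\le4(e+A10^{-R}\delta).
\]
If $c_0$ is small, then $c_1\delta\le b|\tau_w(x)-\tau_w(y)|\le\pi$, so the left side is at least $c_1\delta/4$. Thus $e\ge c_1\delta/32$, which is false for small $c_0$.
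\end{proof}

The rest of the section does not use (A3). We may therefore take the words of length $R$ as letters and assume that $R=1$.

\subsection{Random distortion}

By (L3) we can choose numbers $t(a)\ge1$ with $t(a)\le C\ell(a)$ and $\|(Dg_a)^{-1}\|\le e^{t(a)}$. Extend $t$ additively to words. By (L4) and \eqref{gibbs}, there is $\epsilon_1>0$ with
\begin{equation}\label{moment}
\EE\bigl[e^{\epsilon_1t(\omega_{j+1})}\bigm|\FF_j\bigr]\le C.
\end{equation}
Lifting line segments through the local biholomorphism $g_v$ shows that
\begin{equation}\label{ball}
g_v(\B_1)\supset B\bigl(x,e^{-2t(v)}\bigr)\qquad\text{for all }x\in g_v(K),\ v\neq\emptyset.
\end{equation}

\begin{lemma}\label{null}
If $G\not\equiv0$ is holomorphic on $\B_2$, then $G(x(\omega))\ne0$ almost surely.
\end{lemma}

\begin{proof}
Let $U_j\coloneqq\log|G\circ g_{\omega|_j}|$ for $j\ge1$. By (A1), $\sup_{\B_2}U_{j+1}\le\sup_{\B_1}U_j$. With \eqref{three} and \eqref{ball} this gives
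\[
\sum_{j=1}^{n-1}\beta(U_j)\le\sup_{\B_2}U_1-\sup_{\B_2}U_n\le C\beta(U_1)\,t(\omega|_n).
\]
The right side is almost surely $O(n)$, so $\liminf\beta(U_j)<\infty$.

Suppose that the event $\{G(x(\omega))=0\}$ has positive probability. By the martingale convergence theorem, we can choose $\omega$ as above so that the conditional probability of this event given $\omega|_j$ tends to $1$. By \eqref{gibbs}, the functions $G\circ g_{\omega|_j}$ then vanish on sets whose probability tends to $1$. Normalize them to have supremum $1$ on $\B_2$, and take a limit along a subsequence on which $\beta(U_j)$ is bounded. The limit is a non-zero holomorphic function that vanishes on $K$. This contradicts (A2).
\end{proof}

For a word $w$, put
\[
D(w)\coloneqq\sup_{\B_2}\|Dg_w\|,\qquad D'(w)\coloneqq\sup_{\B_1}\|Dg_w\|,\qquad\beta(w)\coloneqq\log\frac{D(w)}{D'(w)}.
\]
Thus $\beta(w)$ is the value of $\beta$ on the psh function $\log\|Dg_w\|$. By (A1),
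\begin{equation}\label{contract}
D(aw)\le D(w)/10,\qquad D(wa)\le D'(w)/10.
\end{equation}
By the chain rule, \eqref{ball}, and \eqref{three}, for $v\neq\emptyset$ and $x\in g_v(K)$,
\begin{equation}\label{lower}
D'(wv)\ge e^{-t(v)}\sup_{B(x,e^{-2t(v)})}\|Dg_w\|\ge D(w)\,e^{-Ct(v)(1+\beta(w))}.
\end{equation}
In particular $\beta(wv)\le Ct(v)(1+\beta(w))$.

\begin{lemma}[Drift]\label{drift}
For each $\eta>0$ there are $\beta_0\ge1$ and $M_0$ such that every word $w$ with $\beta(w)>\beta_0$ admits $j\in[1,M_0]$ with $\EE\,\beta(w\,\omega|_j)\le\eta\,\beta(w)$.
\end{lemma}

\begin{proof}
Otherwise there are words $w_n$ with $\beta_n\coloneqq\beta(w_n)>n$ and $\EE\beta(w_n\,\omega|_j)>\eta\beta_n$ for all $1\le j\le n$. The functions
\[
U_n\coloneqq\beta_n^{-1}\log\bigl(\|Dg_{w_n}\|/D(w_n)\bigr)
\]
are psh and non-positive on $\B_2$, and $\sup_{\B_1}U_n=-1$. Pass to a subsequence converging almost everywhere to a psh function $U\not\equiv-\infty$.

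Fix $M$, and let $B_M(\omega)$ be the ball of radius $e^{-2t(\omega|_M)}$ about $x(\omega)$. By \eqref{contract} and \eqref{lower},
\[
\sum_{j=1}^{M-1}\beta(w_n\,\omega|_j)\le\log\frac{D(w_n)}{D(w_n\,\omega|_M)}\le t(\omega|_M)-\beta_n\sup_{B_M(\omega)}U_n .
\]
By \eqref{three}, $0\le-\sup_{B_M(\omega)}U_n\le Ct(\omega|_M)$. Divide by $\beta_n$, take expectations, and let $n\to\infty$. Fatou's lemma gives
\begin{equation}\label{contra}
(M-1)\eta\le\EE\Bigl[-\sup_{B_M(\omega)}U\Bigr].
\end{equation}

By Siu's theorem and Lemma~\ref{null}, the Lelong number of $U$ at $x(\omega)$ is almost surely zero. So $-\sup_{B_M(\omega)}U=e_M(\omega)\,t(\omega|_M)$, where $e_M\to0$ almost surely. The functions $e_M$ are uniformly bounded by \eqref{three}, and $\EE\,t(\omega|_M)^2\le CM^2$. By the Cauchy--Schwarz inequality, the right side of \eqref{contra} is $o(M)$. This is a contradiction.
\end{proof}

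Fix $\beta_0$ and $M_0$ for $\eta=1/(2C_0)$. Write $\omega(i,j)\coloneqq\omega_{i+1}\cdots\omega_j$. A time $j\ge i$ is \emph{regular for $i$} if $\beta(\omega(i,j))\le\beta_0$. The time $j=i$ is always regular. An \emph{excursion for $i$} is an interval $[j,j']$ between consecutive regular times, and its \emph{weight} is $t(\omega(j,j'))$.

\begin{lemma}\label{excursion}
There is $\epsilon>0$ such that, if $j$ is regular for $i$, then the weight $t$ of the excursion starting at $j$ satisfies $\EE[e^{2\epsilon t}\mid\FF_j]\le C$.
\end{lemma}

\begin{proof}
All expectations are conditional on $\FF_j$. At time $j+1$ the expectation of $\beta$ is at most $C$, by \eqref{lower}. As long as $\beta>\beta_0$, advance by the number of letters given by Lemma~\ref{drift}. By \eqref{gibbs}, each such step at least halves the expectation of $\beta$ on the event that the process has not stopped. So $j'-j>1+qM_0$ has probability at most $C2^{-q}$.

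By \eqref{moment} and Jensen's inequality, $\EE\,e^{4\epsilon t(\omega(j,j+n))}\le C^{4\epsilon n/\epsilon_1}$ for $4\epsilon\le\epsilon_1$. Apply the Cauchy--Schwarz inequality on each event $\{j'-j=n\}$, and sum over $n$ with $\epsilon$ small.
\end{proof}

\subsection{Cancellation at the critical scale}

\begin{lemma}\label{gain}
For each $L\ge1$ there are $\eta_0>0$ and a finite set $\mathcal V$ of words with the following property. Suppose that $\beta(w)\le\beta_0$, that $1\le bD(w)\le L$, and that $\chi$ satisfies \eqref{pair}. Then $\chi\le1-\eta_0$ on $g_{wv}(K)$ for some $v\in\mathcal V$.
\end{lemma}

\begin{proof}
The maps $b(g_w-g_w(0))$ lie in a compact family of holomorphic maps $\Phi$ on $\B_2$ with $\|D\Phi\|\le L$ and $\sup_{\B_1}\|D\Phi\|\ge e^{-\beta_0}$. Fix a cylinder of diameter less than $c_0/L$. By (A2), no such $\Phi$ is constant on it. So it contains two cylinders $g_{v_1}(K)$ and $g_{v_2}(K)$ with disjoint $\Phi$-images. By compactness, finitely many pairs $(v_1,v_2)$ serve for all $\Phi$, with a uniform distance $c_2>0$ between the images.

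For the pair that serves for $w$, we have $c_2\le b|x-y|\le c_0$ for all $x\in g_{wv_1}(K)$ and $y\in g_{wv_2}(K)$. By \eqref{pair}, $\chi\le1-c_0c_2^2$ on one of these two sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{L2}]
Let $n\coloneqq\lceil\log b\rceil$. Since $|\QQ_bu|^2\le\QQ_0|u|^2$, it suffices to bound the right side of \eqref{prod} by $Ce^{-cn}$.

Put $y(i,j)\coloneqq\log\bigl(bD(\omega(i,j))\bigr)$. By \eqref{contract}, this decreases by at least $1$ when $j$ increases by $1$, and also when $i$ decreases by $1$. For each $i\in[1,n]$ there is almost surely a unique excursion $I_i=[j,j']$ for $i$ with $y(i,j)\ge0>y(i,j')$. It starts at a time $j\le2n$. Let $t_i$ be its weight. By \eqref{lower} there is $C_2\ge1$ with
\begin{equation}\label{near}
|y(i,\cdot)|\le C_2t_i\qquad\text{on }I_i.
\end{equation}
Call $i$ \emph{long} if $t_i>L_0$, and \emph{short} otherwise. The constant $L_0$ is chosen in the first step.

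\emph{Step 1: at least half of the indices are short, with high probability.}
If $I_i$ and $I_{i'}$ meet, then \eqref{near} gives $|i-i'|\le C_2(t_i+t_{i'})$. Select long intervals greedily in order of decreasing weight, discarding those that meet one already selected. Selecting $I_i$ removes at most $5C_2t_i$ indices. So if at least $n/2$ indices are long, there is a family of disjoint long intervals of total weight at least $n/(10C_2)$.

Suppose that $I_i$ is long and starts at $j$. Then $j$ is regular for $i$, $y(i,j)\ge0$, and $t_i\ge\max\{L_0,y(i,j)/C_2\}$. For fixed $j$ the numbers $y(i,j)$ are $1$-separated. So Lemma~\ref{excursion} gives
\[
\EE\Bigl[\sum_{I_i\text{ long, starting at }j}e^{\epsilon t_i}\Bigm|\FF_j\Bigr]\le C\sum_{l\ge0}e^{-\epsilon\max\{L_0,\,l/C_2\}}\eqqcolon\nu,
\]
and $\nu\to0$ as $L_0\to\infty$.

Let $X_j$ be the sum of $\exp(\epsilon\sum t_i)$ over all families of disjoint long intervals in $[j,\infty)$, including the empty family. Then $X_j=1$ for $j>2n$, and
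\[
X_j=X_{j+1}+\sum_{I_i=[j,j']\text{ long}}e^{\epsilon t_i}X_{j'+1}.
\]
The end of an excursion is a stopping time. Backward induction on $j$ therefore gives $\EE[X_j\mid\FF_j]\le(1+\nu)^{2n+1-j}$ for $j\le2n+1$. By Markov's inequality, the probability that at least $n/2$ indices are long is at most
\[
e^{-\epsilon n/(10C_2)}(1+\nu)^{2n+1}.
\]
Fix $L_0$ so large that this is at most $Ce^{-cn}$.

\emph{Step 2: the short indices produce damping.}
Apply Lemma~\ref{gain} with $L\coloneqq e^{C_2L_0}$, and let $M_1$ exceed the lengths of the words in $\mathcal V$. Call $j$ an \emph{opportunity for $i\in[1,n]$} if $j$ is regular for $i$ and $0\le y(i,j)\le\log L$. This event belongs to $\FF_j$. Every short index has an opportunity, by \eqref{near}. Each time is an opportunity for at most $1+\log L$ indices.

Read $\omega$ from left to right. At the first time $j$ that is an opportunity for an unused index, use the least such index $i$ and begin a \emph{trial}. Skip the next $M_1$ letters, and repeat. The trial \emph{succeeds} if the letters after time $j$ begin with the word $v$ that Lemma~\ref{gain} provides for $\omega(i,j)$ and $\chi_i$. In that case $\chi_i(x(\sigma^i\omega))\le1-\eta_0$. By \eqref{gibbs}, each trial succeeds with conditional probability at least some $p>0$.

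Let $S$ be the number of trials and $S'$ the number of successes. Then
\[
\EE\bigl[(1-\eta_0)^{S'}(1-\eta_0p)^{-S}\bigr]\le1 .
\]
Every short index is either used or has an opportunity within $M_1$ steps after the start of a trial. So if at least $n/2$ indices are short, then $S\ge c_3n$ for a constant $c_3>0$. Altogether,
\[
\EE\prod_{i=1}^n\chi_i\bigl(x(\sigma^i\omega)\bigr)\le Ce^{-cn}+(1-\eta_0p)^{c_3n}.\qedhere
\]
\end{proof}

\section{Analytic repellers}\label{sR}

\begin{proof}[Proof of Theorem~\ref{A}]
The map $f|_X$ is open and expanding. It has Markov partitions $\{R_i\}$ of arbitrarily small diameter, and $s_0$ is the zero of the pressure of $-s\phi$; see \cite[Chapters~4--6]{PU10}. Complexify $f$ and $\phi$. The inverse branches along backward orbits in $X$ then extend to complex balls of a fixed radius, with exponentially small derivatives. Take the $R_i$ much smaller than these balls.

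Fix $i$. Let the letters be the paths of first return to the state $i$. Put $K\coloneqq R_i$, and let $g_w$ be the corresponding inverse branches and $\tau_w$ the Birkhoff sums of $\phi$ along them. Then (L1)--(L3) hold.

The equilibrium state of $-s_0\phi$ is unique and fully supported, both on $X$ and on the subshift. So the pressure of $-s_0\phi$ is negative on every proper closed invariant subset. Applied to the paths that avoid $i$, this gives (L4). It also shows that $O(e^{(s_0-\delta)T})$ orbits of length at most $T$, symbolic or not, avoid $i$ or lie over the boundary of the partition. The remaining periodic orbits correspond bijectively to the remaining prime cyclic words. By Theorem~\ref{C}, for each $i$, statement (ii) holds exactly when the system at $i$ is not locally integrable.

If $\phi$ is cohomologous to a locally constant function, then all temporal distances are locally constant. So (ii) fails.

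Conversely, suppose that (ii) fails, so the system at every $i$ is locally integrable. For nearby $x,y\in X$ and an infinite sequence $\xi=(g_j)$ of inverse branches, put $\Delta_\xi(x,y)\coloneqq\sum_{j\ge1}(\phi(g_jx)-\phi(g_jy))$. By mixing, every $\xi$ defined on $R_i$ is a limit of sequences that return to $i$ infinitely often. By Lemma~\ref{closure} there is therefore $r>0$ such that $\Delta_\xi(x,y)$ does not depend on $\xi$ when $x$ and $y$ lie in the same $R_i$ at distance less than $r$.

Let $\Lambda$ be the operator that averages a function over the preimages in $X$. The number of these is locally constant. By the Ruelle--Perron--Frobenius theorem, $\Lambda^n\phi$ converges exponentially to a constant $\bar\phi$. Put $H\coloneqq\sum_{n\ge1}(\Lambda^n\phi-\bar\phi)\in C(X)$. For $y$ near $x$, the difference $H(x)-H(y)$ is an average of the numbers $\Delta_\xi(x,y)$.

Put $\phi_1\coloneqq\phi+H-H\circ f$. Then $\phi_1(x)-\phi_1(y)$ is a difference of two averages of the numbers $\Delta_\xi(f(x),f(y))$. If $y$ is close enough to $x$, then $f(x)$ and $f(y)$ lie in a common $R_i$, so this difference is zero. Thus $\phi_1$ is locally constant, and (i) fails.
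\end{proof}

\section{Endomorphisms of projective spaces}\label{sE}

\subsection{Good inverse branches}

We use the Fubini--Study metric, with K\"ahler form $\omega_{FS}$. Let $\Lambda\coloneqq d^{-k}f_*$. It is the transition operator of the random backward orbit $(x_{-j})$, for which $\mu$ is stationary and ergodic. Let $\Sigma$ be the union of the critical set and its image, and put $\theta\coloneqq d^{-1/8}$. We need the following facts; see \cite{BD99, DS10}.

\begin{enumerate}
\item[(E1)] Almost surely, the inverse branches $g_j$ along $(x_{-j})$ are defined on a ball about $x_0$, and $\|Dg_j\|=O(\theta^{2j})$ there.
\item[(E2)] $\mu\{\dist(\cdot,\Sigma)\le r\}\le Cr^c$.
\item[(E3)] There is a proper algebraic set $\mathcal E$ such that the preimages of each point outside $\mathcal E$ equidistribute toward $\mu$.
\item[(E4)] The Green current $T_f$ has continuous potentials, and $f_*T_f=d^{k-1}T_f$. Quasi-psh functions are $\mu$-integrable. Those with $dd^cv\ge-T_f$ and $\int v\,d\mu=0$ have a common upper bound $C_3\ge1$.
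\item[(E5)] The map $f^n$ has at most $d^{kn}+O(d^{(k-1)n})$ fixed points.
\end{enumerate}

By (E1), (E2), and the Borel--Cantelli lemma, we can fix a non-periodic point $z_0\in J$ and constants $L\geq 1$ and $r_0>0$ with the following two properties. For the backward orbit starting at $z_0$,
\begin{equation}\label{far}
\dist(x_{-j},\Sigma)\le\theta^{j/4}\quad\text{has probability }O(\rho^j).
\end{equation}
With probability at least $1/2$, its branches are defined on $B(z_0,r_0)$ and satisfy
\begin{equation}\label{strong}
\|Dg_j\|\le L\theta^{2j},\qquad\dist(g_j(z_0),\Sigma)\ge2\theta^{j/2}/L\qquad\text{for all }j\ge1.
\end{equation}

Choose $n_1$ with $L\theta^{n_1}\le1/80$. Choose $r$ with $4r<\min\{r_0,L^{-2}\}$ so small that $B(z_0,4r)$ is disjoint from its images under $f^j$ for $1\le j<n_1$. Put
\[
B_j\coloneqq B\bigl(z_0,3r+r/(j+1)\bigr),\qquad B_\infty\coloneqq B(z_0,3r),\qquad B_*\coloneqq B(z_0,r).
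\]

A \emph{good branch of order $n$} is a sequence of holomorphic maps $g_j\colon B_j\to\Pk$, $0\le j\le n$, with $g_0=\mathrm{id}$ and $f\circ g_j=g_{j-1}$, such that for $1\le j\le n$:
\begin{enumerate}
\item[(G1)] $\|Dg_j\|\le L\theta^j$ and $\dist(g_j(B_j),\Sigma)\ge\theta^{j/2}/L$;
\item[(G2)] if $g_j(B_j)$ meets $B_0$, then $\|Dg_j\|\le\theta^j$.
\end{enumerate}
In the situation of (G2) we have $j\ge n_1$, so $\diam g_j(B_j)\le r/10$. We identify a good branch with its last map.

Truncations of good branches are good. If $g$ is good of order $n\geq1$ with $g(B_n)\subset B_\infty$, and $g'$ is good, then $g'\circ g$ is good. Indeed, $\|Dg\|\le\theta^n$, and the image of $g'_j\circ g$ lies in that of $g'_j$.

Let $q_n$ be $d^{-kn}$ times the number of good branches of order $n$. This is the probability that a backward orbit from a given point of $B_\infty$ follows a good branch for $n$ steps. Branches satisfying \eqref{strong} are good, so $q_n$ decreases to some $q\ge1/2$.

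\begin{lemma}\label{fail}
We have $q_n-q_{n+1}=O(\rho^n)$.
\end{lemma}

\begin{proof}
Let $n$ be large. By (G1), each good branch of order $n$ has $d^k$ lifts $g$ defined on $B_n$. The images of all these lifts are pairwise disjoint, and each is small enough to lie in one of finitely many fixed charts. As in \cite{BD01},
\[
\sum_g\int_{B_n}g^*\omega_{FS}\wedge\omega_{FS}^{k-1}\le\int\omega_{FS}\wedge(f^{n+1})^*\omega_{FS}^{k-1}\le Cd^{(k-1)n}.
\]
The submean inequality gives $\sum_g\sup_{B_{n+1}}\|Dg\|^2\le Cn^{4k}d^{(k-1)n}$. Hence all but $O(\rho^nd^{kn})$ lifts satisfy $\|Dg\|\le\theta^{n+1}$ on $B_{n+1}$. By \eqref{far}, all but $O(\rho^nd^{kn})$ satisfy $\dist(g(z_0),\Sigma)>\theta^{(n+1)/4}$. A lift with both properties is good.
\end{proof}

\subsection{Loops and renewal times}

Let $V$ be the connected component containing $B_*$ of the union of the sets $g(B_*)$, over all good branches $g$ of order $n\ge0$.

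\begin{lemma}\label{nice}
We have $V\subset B(z_0,2r)$. If $g$ is good and $g(V)$ meets $V$, then $g(V)\subset V$.
\end{lemma}

\begin{proof}
Define $V_n$ like $V$, using orders at most $n$. We prove that $V_n\subset B(z_0,2r)$ by induction. A point of $V_n\setminus B_*$ lies in a connected finite union $Y$ of sets $g(B_*)$, of orders in $[1,n]$, that meets $B_*$. Let $j$ be the least of these orders, attained by $g$. Then $f^j(Y)\subset V_{n-j}\subset B(z_0,2r)$. Now $g(B(z_0,2r))$ is a component of $f^{-j}(B(z_0,2r))$, so it contains $Y$. By (G2), $\diam Y\le r/10$. This completes the induction.

For the second statement, $V$ is a union of sets $g'(B_*)$ for which $g\circ g'$ is good. So $g(V)$ is a connected union of sets from the defining family, and it lies in $V$ if it meets $V$.
\end{proof}

A \emph{loop} is a good branch $g$ of positive order with $g(V)\subset V$. Compositions of loops are loops. Our letters are the loops that are not compositions of two loops. We write $n(w)$ for the order of a word $w$.

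Given a two-sided orbit $(x_j)$, call $j$ a \emph{renewal time} if $x_j\in V$ and the backward orbit of $x_j$ follows a good branch forever. By Lemma~\ref{nice}, the segment between two renewal times follows a loop. Conversely, if $i$ is a renewal time, $x_j\in V$, and the segment from $j$ back to $i$ follows a loop, then $j$ is a renewal time. It follows that the segment between two renewal times is a letter exactly when these times are consecutive.

\begin{prop}\label{tails}
Let $a_n$ be the number of letters of order $n$. Then $\sum_na_nd^{-kn}=1$ and $a_nd^{-kn}=O(\rho^n)$.
\end{prop}

\begin{proof}
For the stationary process, $0$ is a renewal time with probability $q\mu(V)>0$. The times $0$ and $-n$ are consecutive renewal times with probability $\mu(V)a_nd^{-kn}q$. The first claim follows from Poincar\'e recurrence. For the second, we show that with probability $1-O(\rho^n)$ there is a renewal time in $(-n,0)$.

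\emph{Step 1: visits to $V$.} Take a homogeneous polynomial $F\neq0$ that vanishes on $\mathcal E$, and let $G$ be the Green function of a lift of $f$. Put $v\coloneqq(\deg F)^{-1}\log|F|-G+\mathrm{const}$, normalized so that $\int v\,d\mu=0$. By (E4), $d^n\Lambda^nv\le C_3$ for all $n$. The function
\[
W\coloneqq\sum_{n\ge0}(2/3)^n\,(C_3-d^n\Lambda^nv)
\]
is non-negative, lower semicontinuous, $\mu$-integrable, and infinite on $\mathcal E$. It satisfies $\Lambda W\le\frac34W+3C_3$. Hence $\Lambda^NW\le\frac34W+12C_3$ for all $N\ge1$.

The set $\{W\le100C_3\}$ is compact and misses $\mathcal E$. By (E3), it is covered by the open sets $f^j(V)$, $1\le j\le N$, for some $N$. Let $S_n$ count the $j\in[1,n]$ with $x_{-j}\in V$. For small $\eta>0$ we claim that, for every starting point $x$ with $W(x)<\infty$,
\[
\EE_x\bigl[2^{-S_N}(1+\eta W(x_{-N}))\bigr]\le\rho\,(1+\eta W(x)).
\]
Indeed, if $W(x)\le100C_3$, the left side is at most $1-\frac12d^{-kN}+100C_3\eta$. Otherwise it is at most $1+0.87\,\eta W(x)$. Iterating and integrating against $\mu$, we get $\EE\,2^{-S_n}=O(\rho^n)$. So for some $c>0$ we have $S_{n-1}\ge cn$ with probability $1-O(\rho^n)$.

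\emph{Step 2: trials.} Begin a trial at the first visit of $(x_{-j})_{j\ge1}$ to $V$. It lasts until the orbit stops following a good branch. Begin the next trial at the first visit to $V$ from then on, and so on. Independently of what came before, a trial has duration $j$ with probability $q_{j-1}-q_j$, and it never ends with probability $q$. By Lemma~\ref{fail}, the total duration of the trials that end has an exponential moment.

If there is no renewal time in $(-n,0)$, then every visit counted by $S_{n-1}$ occurs during a trial that ends. So either $S_{n-1}<cn$, or this total duration is at least $cn$. Both events have probability $O(\rho^n)$.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}

Let $K\coloneqq\overline{J\cap V}$, embedded in $\C^{2k}$ by $z\mapsto(z,\bar z)$ in an affine chart. A word $w$ with branches $g_1,\dots,g_{n(w)}$ defines $g_w\coloneqq g_{n(w)}$ and $\tau_w\coloneqq\sum_{j\geq1}\phi\circ g_j$. We extend $g_w$ holomorphically by $(z,z')\mapsto\bigl(g_w(z),\overline{g_w(\bar z')}\bigr)$.

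\emph{These data form a loop system.} For $\mu$-almost every $x\in V$, some orbit through $x$ has a renewal time at $0$ and infinitely many later ones. So $x$ is a point $x(\omega)$. Together with (G2), this gives (L1).

By (G1), the sums $\sum_j\psi\circ g_j$ extend to a fixed complex neighborhood of $K$, with bounded derivatives. The gradient of $\log|\Jac f|$ is $O(1/\dist(\cdot,\Sigma))$. So (G1) also bounds the gradient of $\sum_j\log|\Jac f|\circ g_j$ on $B_\infty$. Up to fixed analytic functions of $z$ and $g_w(z)$, this sum is the pluriharmonic function $-\log|\det Dg_w|$. Hence it extends in the same way.

On a repelling orbit of period $n$, the sum of $\log|\Jac f|$ lies in $[0,C_4n]$, where $C_4\ge1$ depends only on $f$. Put $M\coloneqq\|\psi\|_\infty+C_4|\alpha|$. Every orbit that we count, of period $n$, has length in $[(\kappa-M)n,(\kappa+M)n]$. This gives (L2), and (L3) follows because $f$ is Lipschitz. By Proposition~\ref{tails}, the abscissa $s_0$ of the system is at least $k\log d/(\kappa+M)$. The series over letters converges for $s>\max\{0,\log(\rho d^k)\}/(\kappa-M)$. So (L4) holds if $\kappa_f$ is large.

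\emph{The system codes almost all periodic orbits.} By recurrence, some loop maps a point of $V$ into $B(z_0,r/2)$. By (G2) we get a word $v_*$ with $g_{v_*}(\overline V)\subset B_*$. Let $w$ be a prime cyclic word that contains $v_*$. The orbit of $x_w$ is repelling, and it lies in $V$ at every junction between two letters. So the junctions are exactly its renewal times. Hence this orbit has period $n(w)$, and it determines $w$.

Let $N_n$ be the sum of $n(w)$ over all prime cyclic words with $n(w)\mid n$. With $A(z)\coloneqq\sum_na_nd^{-kn}z^n$ we have
\[
\sum_nN_nd^{-kn}z^n=\frac{zA'(z)}{1-A(z)}.
\]
Let $e$ be the greatest common divisor of the orders of the letters. By Proposition~\ref{tails}, $A$ is holomorphic in a disk of radius greater than $1$. The zeros of $1-A$ in the closed unit disk are the $e$-th roots of unity, and they are simple. So $N_n=(e+O(\rho^n))d^{kn}$ when $e\mid n$. By Lemma~\ref{avoid} for the potential $1$, the words that avoid $v_*$ contribute $O(\rho^nd^{kn})$.

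Comparison with (E5) shows that $e=1$, and that all but $O(\rho^nd^{kn})$ orbits of period $n$ are coded by words containing $v_*$. Here $\rho$ depends only on $f$, and we may take $\rho d^k>1$. The number of uncoded orbits of length at most $T$ is therefore $O\bigl((\rho d^k)^{T/(\kappa-M)}\bigr)$. If $\kappa_f$ is large, this is $O(e^{(s_0-\delta)T})$. So the two meanings of $s_0$ agree, and by Theorem~\ref{C}, statement (ii) holds exactly when the loop system is not locally integrable.

\emph{The two notions of local integrability agree.} Suppose that the system is not locally integrable. Then some $\Delta_\xi-\Delta_{\xi'}$ is non-constant on a component $Z'$ of $Z$. This remains true for all pairs of pasts sharing long enough suffixes with $\xi$ and $\xi'$. Such pairs occur with positive probability from every point of $V$. By Lemma~\ref{closure}, their temporal distances are non-constant on every non-empty relatively open subset of $K\cap Z'$. Since $\mu(K\cap Z'\cap V)>0$, the potential $\phi$ is not locally integrable.

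Conversely, suppose that the system is locally integrable. Take a typical point $x$ and two typical backward orbits of $x$. By ergodicity there are arbitrarily large $N$ such that $f^N(x)\in V$ and the first backward orbit, started from $f^N(x)$, follows branches $g_j$ satisfying \eqref{strong}.

Let $g'_j$ be the branches at $x$ along the second backward orbit. By (E1) and (E2), for large $N$ the maps $g'_j\circ g_N$ are defined on $B_0$. Their derivatives are $O(\theta^{2(j+N)})$, and their images have distance at least $c\theta^{j/4}$ from $\Sigma$. So the second orbit also follows a good branch forever from $f^N(x)$. Both orbits have infinitely many renewal times in the past, so they define left-infinite words.

The temporal distance of these two words is locally constant on $K$. Up to a constant, it is the difference of the two functions $\Delta$ at $x$, composed with $g_N$. Since $f^N(J)\subset J$, that difference vanishes near $x$ in $J$. Thus $\phi$ is locally integrable. \qed

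\begin{rem}\label{generic}
If $\phi$ is locally integrable, then Proposition~\ref{reduce} gives $\ell(va\,va')=\ell(va)+\ell(va')$ for distinct letters $a,a'$ and some unbordered word $v$, which may be taken to contain $v_*$. This is a linear relation among the lengths of three distinct periodic orbits, and there are only countably many such relations. Consider a Banach space of real-analytic functions, continuously embedded in $C(\Pk)$, whose elements can take prescribed values on any finite set. Each relation defines a closed affine hyperplane in it. So for fixed $f$ and $\alpha$, condition (i) of Theorem~\ref{B} holds for a residual set of $\psi$.
\end{rem}

\begin{thebibliography}{AGY06}
\bibitem[ARW]{ARW} A.~Algom, F.~Rodriguez Hertz, Z.~Wang, Spectral gaps and Fourier decay for self-conformal measures in the plane, arXiv:2407.11688.
\bibitem[AGY06]{AGY06} A.~Avila, S.~Gou\"ezel, J.-C.~Yoccoz, Exponential mixing for the Teichm\"uller flow, \emph{Publ. Math. IH\'ES} 104 (2006).
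\bibitem[BJ08]{BJ08} O.~Bandtlow, O.~Jenkinson, Explicit eigenvalue estimates for transfer operators acting on spaces of holomorphic functions, \emph{Adv. Math.} 218 (2008).
\bibitem[BiD24]{BiD24} F.~Bianchi, T.-C.~Dinh, Equilibrium states of endomorphisms of $\Pk$: spectral stability and limit theorems, \emph{Geom. Funct. Anal.} 34 (2024).
\bibitem[BD99]{BD99} J.-Y.~Briend, J.~Duval, Exposants de Liapounoff et distribution des points p\'eriodiques d'un endomorphisme de $\mathbb{CP}^k$, \emph{Acta Math.} 182 (1999).
\bibitem[BD01]{BD01} J.-Y.~Briend, J.~Duval, Deux caract\'erisations de la mesure d'\'equilibre d'un endomorphisme de $\Pk(\C)$, \emph{Publ. Math. IH\'ES} 93 (2001).
\bibitem[CS]{CS} M.~Chow, P.~Sarkar, Exponential mixing and essential spectral gaps for Anosov subgroups, preprint, 2024.
\bibitem[De]{De} J.-P.~Demailly, \emph{Complex analytic and differential geometry}, online book.
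\bibitem[DDK]{DDK} H.~de Th\'elin, T.-C.~Dinh, L.~Kaufmann, Exponential equidistribution of periodic points for endomorphisms of $\Pk$, preprint, 2025.
\bibitem[DS10]{DS10} T.-C.~Dinh, N.~Sibony, Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings, in \emph{Lecture Notes in Math.} 1998, Springer, 2010.
\bibitem[Db11]{Db11} N.~Dobbs, Nice sets and invariant densities in complex dynamics, \emph{Math. Proc. Cambridge Philos. Soc.} 150 (2011).
\bibitem[Do98]{Do98} D.~Dolgopyat, On decay of correlations in Anosov flows, \emph{Ann. of Math.} 147 (1998).
\bibitem[EM04]{EM04} A.~Eskin, G.~Margulis, Recurrence properties of random walks on finite volume homogeneous manifolds, in \emph{Random walks and geometry}, de Gruyter, 2004.
\bibitem[LP23]{LP23} J.~Li, W.~Pan, Exponential mixing of geodesic flows for geometrically finite hyperbolic manifolds with cusps, \emph{Invent. Math.} 231 (2023).
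\bibitem[LZ]{LZ} Z.~Li, T.~Zheng, Prime orbit theorems for expanding Thurston maps: Latt\`es maps and split Ruelle operators, arXiv:2312.06688.
\bibitem[MU03]{MU03} R.~D.~Mauldin, M.~Urba\'nski, \emph{Graph directed Markov systems}, Cambridge Univ. Press, 2003.
\bibitem[Na05]{Na05} F.~Naud, Expanding maps on Cantor sets and analytic continuation of zeta functions, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 38 (2005).
\bibitem[OW17]{OW17} H.~Oh, D.~Winter, Prime number theorems and holonomies for hyperbolic rational maps, \emph{Invent. Math.} 208 (2017).
\bibitem[PP90]{PP90} W.~Parry, M.~Pollicott, Zeta functions and the periodic orbit structure of hyperbolic dynamics, \emph{Ast\'erisque} 187--188 (1990).
\bibitem[PS98]{PS98} M.~Pollicott, R.~Sharp, Exponential error terms for growth functions on negatively curved surfaces, \emph{Amer. J. Math.} 120 (1998).
\bibitem[PU10]{PU10} F.~Przytycki, M.~Urba\'nski, \emph{Conformal fractals: ergodic theory methods}, Cambridge Univ. Press, 2010.
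\bibitem[RL07]{RL07} J.~Rivera-Letelier, A connecting lemma for rational maps satisfying a no-growth condition, \emph{Ergodic Theory Dynam. Systems} 27 (2007).
\bibitem[Ru76]{Ru76} D.~Ruelle, Zeta-functions for expanding maps and Anosov flows, \emph{Invent. Math.} 34 (1976).
\bibitem[Ru90]{Ru90} D.~Ruelle, An extension of the theory of Fredholm determinants, \emph{Publ. Math. IH\'ES} 72 (1990).
\bibitem[Si74]{Si74} Y.-T.~Siu, Analyticity of sets associated to Lelong numbers and the extension of closed positive currents, \emph{Invent. Math.} 27 (1974).
\bibitem[St11]{St11} L.~Stoyanov, Spectra of Ruelle transfer operators for Axiom A flows, \emph{Nonlinearity} 24 (2011).
\bibitem[SUZ14]{SUZ14} M.~Szostakiewicz, M.~Urba\'nski, A.~Zdunik, Stochastics and thermodynamics for equilibrium measures of holomorphic endomorphisms on complex projective spaces, \emph{Monatsh. Math.} 174 (2014).
\bibitem[TZ23]{TZ23} M.~Tsujii, Z.~Zhang, Smooth mixing Anosov flows in dimension three are exponentially mixing, \emph{Ann. of Math.} 197 (2023).
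\end{thebibliography}

\end{document}
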